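\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Af}{\mathbb A_f}

\title{Exponents in Arthur packets and the Sakellaridis--Venkatesh conjecture for symplectic and orthogonal symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Using Arthur's classification, we prove the conjecture of Sakellaridis and Venkatesh on the Plancherel decomposition for all non-tempered symmetric spaces of the $p$-adic groups $Sp_{2N}$, and for the quotients of the quasi-split groups $O_{2N}$ by $U_N$ or $GL_N$. For $Sp_{4n}/Sp_{2n}\times Sp_{2n}$ and $O_{2N}/GL_N$ we also list the discrete series.
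\end{abstract}

We fix a finite extension $F$ of $\mathbb Q_p$, and write $S_a$ for the irreducible representation of $SL(2,\mathbb C)$ of dimension $a$.

To a spherical variety $X=G/H$, Sakellaridis and Venkatesh attach a group $\check G_X$ and a morphism $\check G_X\times SL(2,\mathbb C)\to\check G$. A tempered parameter $\phi$ with values in $\check G_X$ thus gives an Arthur packet $\Pi_\phi$ of $G$. Their local conjecture (\cite{SV}, 1.3.1 and 16.2.2) says that $L^2(X)$ is a direct integral of members of these packets, for the natural measure on the set of $\phi$. There are two assertions here. One describes the support of $L^2(X)$. The other concerns the measure, and says in particular that a discrete series of $X$ has an elliptic parameter.

We prove both for the following spaces. In the table $E$ is a quadratic \'etale $F$-algebra, with character $\eta_E$, the group $G$ is quasi-split, and $k\geq1$. If $E$ is split, $Sp_{2n}(E)$ is $Sp_{2n}\times Sp_{2n}$ and $U_N(E)$ is $GL_N$.
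$$
\begin{array}{c|c|c|c}
 &G&H&\psi_0\\ \hline
(a)&Sp_{4n}&Sp_{2n}(E)&1\\
(b)&O_{4n}&U_{2n}(E)&0\\
(c)&O_{4n+2}&U_{2n+1}(E)&1\oplus\eta_E\\
(d)&Sp_{4n+2k}&Sp_{2n}\times Sp_{2n+2k}&1\otimes S_1\otimes S_{2k+1}
\end{array}
$$
In every case $\check G_X=Sp(2n,\mathbb C)$. Let $\Phi_n$ be the set of tempered symplectic representations of $W_F\times SL(2,\mathbb C)$ of dimension $2n$. For $\phi\in\Phi_n$, the packet $\Pi_\phi$ is that of $\phi\boxtimes S_2\oplus\psi_0$. One calls $\phi$ elliptic if it is a sum of distinct irreducible symplectic representations. Any $\phi$ has the form $\phi'\oplus\bigoplus_i(\delta_i\oplus\tilde\delta_i)$ with $\phi'$ elliptic and the $\delta_i$ irreducible. The unitary unramified twists of the $\delta_i$ form a compact torus, and the natural measure $d\phi$ is the sum of the images of the Haar measures of these tori. We show in \ref{final} that
$$
L^2(X)\simeq\int^\oplus_{\Phi_n}\mathcal H_\phi\,d\phi,
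$$
where $\mathcal H_\phi$ is a sum, possibly empty, of members of $\Pi_\phi$. The only other symmetric spaces of $Sp_{2N}$ are the $Sp_{2N}/U_N(E)$. They are strongly tempered \cite{GO}, so their Plancherel measure is absolutely continuous with respect to that of the group (\cite{SV}, 6.2). The question is therefore settled for every symmetric space of $Sp_{2N}$. In cases (a), (b), (c) with $E$ split we go further (cf.\ \ref{explicit}): the discrete spectrum is the sum, with multiplicity one, of the Langlands packets inside the $\Pi_\phi$ with $\phi$ elliptic.

Outside the strongly tempered case, Gan and Gomez \cite{GG} treated many spaces, mostly of low rank, by theta correspondence; these include $Sp_{2N}/Sp_{2N-2}$. In arbitrary rank there are the Plancherel formulas of Beuzart-Plessis for $GL_n(E)/GL_n(F)$ \cite{BP} and of Lapid and Offen for $GL_{2n}/Sp_{2n}$ \cite{LO}, and the work of M{\oe}glin and Renard over the reals \cite{MR}. For $Sp_{4n}/Sp_{2n}\times Sp_{2n}$, the invariant forms on the representations of our list were studied in \cite{GRS} and \cite{LM}, and the absence of cuspidal ones goes back to \cite{AGR}. The result closest to ours is in \cite{SV}, 16.3. It derives the $SL(2)$-type of the spectrum from Arthur's conjectures, by the method of Burger, Li and Sarnak \cite{BLS} and Clozel \cite{Cl}. Our proof of the assertion on the support is that argument, carried out on definite groups, where the Ramanujan conjecture is known. It gives no information on the measure. As far as I know, the assertion on the measure and the exhaustion of the discrete series were open for these spaces in general rank.

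The method for these comes from M{\oe}glin's paper \cite{M}. She shows that the second copy of $SL(2,\mathbb C)$ bounds the exponents of every member of an Arthur packet, and that the Jacquet modules along \emph{decreasing} sequences can be read off from the parameter. For our packets the bound is $1/2$. So we look only at the part of a Jacquet module where this bound is attained. Just two kinds of orbits of the parabolic subgroup on $X$ can contribute to it, and square integrability eliminates one (cf.\ \ref{orbits}). The other produces a distinguished representation of a smaller group, which must again lie in one of our packets. If $\phi$ has a repeated summand, the decreasing Jacquet modules show that it does not (cf.\ \ref{repeated}). Case (d) is then reduced to case (a) by the Weil representation.

\tableofcontents

\bigskip
\noindent{\bf Standing conventions.}

We use Arthur's classification \cite{A} and its extension by Ta\"\i bi \cite{T}. Our results inherit their hypotheses, which \cite{AGIKMS} reduces to the twisted weighted fundamental lemma. Packets are taken for the full orthogonal group; they are stable under twisting by the determinant. Results on connected groups are applied to the identity component. Induction and Jacquet functors are normalized. A \emph{discrete series of $X$} is an irreducible subrepresentation of $L^2(X)$.

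\section{The packets $\Pi_\phi$ and their extreme exponent}

\subsection{Segments and Jacquet modules}\label{notation}
Put $\nu=|\det|$. For $\rho$ unitary cuspidal, $\langle x,y\rangle_\rho$ is the irreducible submodule of $\rho\nu^x\times\rho\nu^{x-1}\times\cdots\times\rho\nu^y$. We identify tempered representations of linear groups with their parameters. Thus $\delta=\rho\otimes S_a$ is the discrete series $\langle(a-1)/2,-(a-1)/2\rangle_\rho$, and a tempered $\varpi$ is a sum of such $\delta$. We write $u(\varpi)$ for the irreducible submodule of $\varpi\nu^{-1/2}\times\varpi\nu^{1/2}$. The representation $u(\delta)\times\delta\nu^{-1/2}$ is irreducible (\cite{MW}, I.6.3).

Let $V$ be the space on which $G$ acts. Let $P_m$ be the stabilizer of an isotropic subspace $U_m$ of dimension $m$, and $r_m$ its Jacquet functor. The \emph{slope} of an irreducible representation of $GL_m$ is the real number $e$ such that its central character has absolute value $|\cdot|^{me}$. The slopes of $\pi$ are those of the $\tau$ such that some $\tau\otimes\sigma$ is a constituent of some $r_m\pi$. They are $\geq0$ when $\pi$ is tempered.

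With $\rho$ fixed, $\Jac_{x_1,\dots,x_l}\pi\neq0$ means that a Jacquet module of $\pi$ has a constituent $\rho\nu^{x_1}\otimes\cdots\otimes\rho\nu^{x_l}\otimes\sigma$. By the geometric lemma, $r_m(\tau\rtimes\sigma)$ is glued from the representations
$$
(\tau_1\times\sigma_1\times\tilde\tau_3)\otimes(\tau_2\rtimes\sigma_2),\eqno(1)
$$
where $\tau_1\otimes\tau_2\otimes\tau_3$ and $\sigma_1\otimes\sigma_2$ occur in Jacquet modules of $\tau$ and $\sigma$.

\subsection{Known properties of the packets}\label{known}
The members of $\Pi_\phi$ are unitary. If $\phi=\phi'\oplus\delta\oplus\tilde\delta$, they are the irreducible summands of the $u(\delta)\rtimes\pi'$ with $\pi'\in\Pi_{\phi'}$. Similarly, a tempered representation whose parameter contains $\delta\oplus\tilde\delta$ embeds in some $\delta\rtimes\sigma$ (\cite{A}, 2.4).

The support of a parameter is the multiset obtained by replacing each $\rho\otimes S_a$ by its segment. Suppose $\pi$ is a subquotient of $\rho_1\nu^{x_1}\times\cdots\times\rho_l\nu^{x_l}\rtimes\sigma$ with $\sigma$ cuspidal. Its \emph{extended support} consists of the $\rho_i\nu^{x_i}$, their contragredients, and the support of the parameter of $\sigma$. Let $\pi$ belong to the packet of $\psi=\bigoplus\rho\otimes S_a\otimes S_b$. The following are proved in \cite{M}, 4.1, 7.2, 2.2 and 6.4 respectively.
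\begin{itemize}
\item[(M1)] The extended support of $\pi$ is the support of the restriction of $\psi$ to $W_F$ times the diagonal $SL(2,\mathbb C)$.
\item[(M2)] The Langlands exponents of $\pi$ are at most $\max(b-1)/2$.
\item[(M3)] Fix $\rho$. Attach to each summand $\rho\otimes S_a\otimes S_b$ the decreasing segment $[(a-b)/2,1-(a+b)/2]$, which we call its \emph{row}. If $x_1\geq\cdots\geq x_l$ and $\Jac_{x_1,\dots,x_l}\pi\neq0$, the multiset of the $x_i$ is a union of initial segments, possibly empty, one from each row.
\item[(M4)] If $\pi$ is unramified, then $\psi$ is unramified and every $a$ equals $1$.
\end{itemize}

Tensoring with $S_2$ is injective on the representation ring of $SL(2,\mathbb C)$. So (M1) shows that the $\Pi_\phi$ are pairwise disjoint.

\begin{rem}\label{support}
If $\pi\in\Pi_\phi$ is a subquotient of $\delta\nu^{-1/2}\rtimes\pi_1$ with $\pi_1\in\Pi_{\phi_1}$, then $\delta$ is symplectic and $\phi=\phi_1\oplus\delta$.
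\end{rem}
Indeed, both extended supports are stable under $\rho\nu^x\mapsto\rho\nu^{-x}$, and their difference is the support of $\delta\nu^{-1/2}\oplus\tilde\delta\nu^{1/2}$. Hence $\delta\simeq\tilde\delta$, the difference is the support of $\delta\otimes S_2$, and $\phi=\phi_1\oplus\delta$. An irreducible orthogonal representation has even multiplicity in both $\phi$ and $\phi_1$, so $\delta$ is symplectic.

\subsection{The part of slope $-1/2$}\label{extreme}
Until the end of this section we exclude case (d). For $\varpi$ and $\pi_0$ irreducible and tempered, let $L(\varpi,\pi_0)$ be the Langlands submodule of $\varpi\nu^{-1/2}\rtimes\pi_0$; we allow $\varpi=0$. Let $\mathcal C$ be the set of all these representations. For a discrete series $\delta$ of $GL_d$, let $N_\delta(\pi)$ be the direct summand of $r_d\pi$ on which $GL_d$ has the cuspidal support of $\delta\nu^{-1/2}$.

\begin{lem}\label{L}
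(i) The slopes of $\varpi\nu^{-1/2}\rtimes\pi_0$ are $\geq-1/2$, and its constituents lie in $\mathcal C$. Every $\Pi_\phi$ is contained in $\mathcal C$.

(ii) Let $\pi=L(\varpi,\pi_0)$, and let $w$ be the multiplicity of $\delta$ in $\varpi$. The constituents of $N_\delta(\pi)$ have the form $\delta\nu^{-1/2}\otimes\sigma$. If $w=0$, then $N_\delta(\pi)=0$. If $w=1$, then $N_\delta(\pi)=\delta\nu^{-1/2}\otimes L(\varpi-\delta,\pi_0)$. If $w\geq2$, the centre of $GL_d$ does not act by scalars on $N_\delta(\pi)$.
\end{lem}
Apply \ref{notation}(1) to $\varpi\nu^{-1/2}\rtimes\pi_0$. The slopes of $\tau_1$, $\sigma_1$, $\tilde\tau_3$ are at least $-1/2$, $0$, $1/2$ respectively. So the Langlands exponents of any constituent are at most $1/2$. The same holds for members of $\Pi_\phi$, by (M2). In both cases they lie in $\frac12\mathbb Z$, by (M1). This gives (i).

The slope $-1/2$ is attained only if $\sigma_1$ and $\tau_3$ are absent and $\tau_1\nu^{1/2}$ is a sum of summands of $\varpi$. Hence $N_\delta$ of the induced representation is glued from $w$ copies of $\delta\nu^{-1/2}\otimes I$, where $I=(\varpi-\delta)\nu^{-1/2}\rtimes\pi_0$. This proves the first two assertions of (ii).

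If $w=1$, then $N_\delta(\pi)=\delta\nu^{-1/2}\otimes\Sigma$ with $0\neq\Sigma\subset I$. An irreducible quotient $\sigma$ of $\Sigma$ lies in $\mathcal C$ and satisfies $\pi\hookrightarrow\delta\nu^{-1/2}\rtimes\sigma$. By uniqueness of Langlands data, $\sigma=L(\varpi-\delta,\pi_0)$. This is the socle of $I$ and occurs once in $I$, so $\Sigma=\sigma$.

If $w\geq2$, then $r_{2d}\pi$ has a quotient $(\delta\times\delta)\nu^{-1/2}\otimes\sigma$. The Jacquet module of $\delta\times\delta$ contains $\delta\otimes\delta$ twice. The extension is not split, because $\delta\times\delta$ is irreducible. A discrete series has no non-split self-extension with a central character. As the centre of $GL_{2d}$ acts by scalars, that of the first $GL_d$ does not. The lemma follows.

\subsection{A repeated summand cannot be removed}\label{repeated}
\begin{prop}\label{P}
Let $\delta=\rho\otimes S_a$ be symplectic. Suppose that $\phi$ contains $\delta$ at least twice and $\rho\otimes S_{a+2}$ at most once. Let $\pi=L(\varpi,\pi_0)\in\Pi_\phi$. Then $\delta$ occurs in $\varpi$. If it occurs exactly once, then $L(\varpi-\delta,\pi_0)\notin\Pi_{\phi-\delta}$.
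\end{prop}
There is $\pi'\in\Pi_{\phi-2\delta}$ with
$$
\pi\hookrightarrow u(\delta)\rtimes\pi'\hookrightarrow\delta\nu^{-1/2}\times\delta\nu^{1/2}\rtimes\pi'.\eqno(1)
$$
So $N_\delta(\pi)\neq0$, and $\delta$ occurs in $\varpi$. Suppose that it occurs once and that $\pi_1=L(\varpi-\delta,\pi_0)$ lies in $\Pi_{\phi-\delta}$. Put $x=a/2$. By (1) and Lemma \ref{L},
$$
\pi_1\hookrightarrow\langle x,1-x\rangle_\rho\rtimes\pi'.\eqno(2)
$$
For our parameters the rows are the $[c/2-1,-c/2]$, one for each summand $\rho\otimes S_c$, and possibly some rows $[0]$ coming from $\psi_0$.

We first show that
$$
\Jac_{x,x-1,\dots,-x}\pi_1\neq0.\eqno(3)
$$
If $\rho\otimes S_{a+2}$ occurs in $\varpi$, then $\pi_1$ embeds in some $\langle x,-x-1\rangle_\rho\rtimes\sigma$, which gives (3). Otherwise $\varpi-\delta$ contains neither $\rho\otimes S_a$ nor $\rho\otimes S_{a+2}$. By (M1), the multiplicity of $\rho\otimes S_{a+1}$ in the parameter of $\pi_0$ is then the sum of the multiplicities of $\rho\otimes S_a$ and $\rho\otimes S_{a+2}$ in $\phi-\delta$. The first is positive by hypothesis. The second is positive by (M3), since (2) gives $\Jac_x\pi_1\neq0$. Hence $\pi_0$ embeds in some $\langle x,-x\rangle_\rho\rtimes\sigma$. Segments centred at $0$ and at $-1/2$ are never linked, so $\langle x,-x\rangle_\rho$ commutes with $(\varpi-\delta)\nu^{-1/2}$. This gives (3) again.

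Next we show that $\Jac_x\pi'\neq0$. By (2), (3) and \ref{notation}(1), the segment $[x,-x]$ is the disjoint union of three decreasing sequences. The first is an initial segment of $[x,1-x]$. The second is an initial segment of $[x-1,-x]$. These two have total length at most $a$. The third is a sequence $\mathcal E$ with $\Jac_{\mathcal E}\pi'\neq0$. If $x\in\mathcal E$, we are done.

If not, $x$ lies in the first sequence. The second is then too short to contain $-x$, so $-x\in\mathcal E$. By (M3), $\mathcal E$ is the whole row $[x-1,-x]$. Thus $N_\delta(\pi')\neq0$, and $\pi'$ embeds in some $\delta\nu^{-1/2}\rtimes\sigma$. Since $u(\delta)$ commutes with $\delta\nu^{-1/2}$, (1) gives
$$
\pi\hookrightarrow\delta\nu^{-1/2}\times\delta\nu^{-1/2}\times\delta\nu^{1/2}\rtimes\sigma.
$$
Then $N_\delta(\pi_1)\neq0$, against Lemma \ref{L}.

So $\pi'$ embeds in some $\rho\nu^x\rtimes\sigma$. As $\rho\nu^x$ commutes with $\langle x,1-x\rangle_\rho$, (2) gives $\Jac_{x,x}\pi_1\neq0$. But at most one row for $\phi-\delta$ begins with $x$. This contradicts (M3) and proves the proposition.

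\section{Jacquet modules of functions on $X$}

\subsection{Open orbits and square integrability}\label{open}
Write $E=F[t]/(t^2-\kappa)$, with $\kappa=1$ in case (d). We view $X=X_n$ as a conjugacy class of endomorphisms $J$ of $V$ such that $J^2=\kappa$ and $\beta_J(v,v')=\langle Jv,v'\rangle$ is alternating. Outside case (d), it is the set of all such $J$ of trace zero. We write $\Sc$ for $C_c^\infty$. An irreducible $\pi$ is \emph{distinguished} if there is a non-zero $G$-map $T:\Sc(X)\to\pi$. We call $T$ square integrable if its transpose sends $\tilde\pi$ into $L^2(X)$. The dimension of the space of such $T$ is the multiplicity of $\pi$ in $L^2(X)$.

For $m$ even, let $X^{(m)}$ be the open set where $\beta_J$ is non-degenerate on $U_m$. On it, $V$ is the orthogonal sum of $U_m\oplus JU_m$ and a $J$-stable complement. The unipotent radical of $P_m$ acts freely, and
$$
r_m\Sc(X^{(m)})\simeq\Sc(GL_m/Sp_m)\otimes\Sc(X_{n-m/2}).
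$$
The modulus character is absorbed by a power of the Pfaffian. Iterating, a sequence $\mathbf m=(m_1,\dots,m_r)$ of even integers gives a Levi subgroup $M$, a space $X_{\mathbf m}=\prod GL_{m_i}/Sp_{m_i}\times X_{n'}$, and a map $\Sc(X_{\mathbf m})\to r_{\mathbf m}\pi$. Call its image $r^T_{\mathbf m}$. These parabolic subgroups are the ones that are split for the involution. We use three known results.
\begin{itemize}
\item[(S1)] $T$ is square integrable if and only if the slopes of all the $r_m^T$ are positive. The corresponding criterion holds modulo the centre for $X_{\mathbf m}$ and for $GL_m/Sp_m$, for representations of finite length with unitary central character \cite{KT}.
\item[(S2)] $L^2(GL_{2d}/Sp_{2d})$ is the integral of the $u(\varpi)$ against the Plancherel measure of $GL_d$. In particular its discrete series modulo the centre are the $u(\delta)$ \cite{LO}.
\item[(S3)] $L^2(X)$ is isomorphic to a subrepresentation of the sum over $\mathbf m$ of the representations induced from the part of $L^2(X_{\mathbf m})$ that is discrete modulo the centre. Each of these is weakly contained in $L^2(X)$ (\cite{De}; \cite{SV}, \S11, for split groups).
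\end{itemize}
In \cite{KT}, (S1) is stated for the constant term of an invariant form, defined by canonical lifts. That constant term is the transpose of $\Sc(X_{\mathbf m})\to r_{\mathbf m}\pi$ under Casselman's pairing. Indeed, if the parabolic orbit of $J$ is open, it contains $K'J$ for a small compact open subgroup $K'$. Pairing $T(1_{K'J})$ with a $K'$-fixed lift gives the value of that lift at $J$, times a volume.

In the rest of this section we again exclude case (d).

\subsection{Distinguished representations in $\mathcal C$}
The next lemma follows the usual proof of the Langlands classification.
\begin{lem}\label{R}
Let $\pi\in\mathcal C$, and let $T:\Sc(X)\to\pi$ be non-zero and not square integrable. Then $\pi$ is a summand of $u(\delta_1)\times\cdots\times u(\delta_r)\rtimes\pi'$, with $r\geq1$ and $\pi'$ a discrete series of some $X_{n'}$.
\end{lem}
Consider a non-zero generalized eigenspace of the centre of $M$ in $r^T_{\mathbf m}$. Applying a suitable element of the group algebra of the centre, we get a non-zero submodule $N$ that has a central character and is still a quotient of $\Sc(X_{\mathbf m})$.

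Suppose first that the least slope $e$ of all the $r^T_m$ is negative. Take the least $m$ for which it occurs, and $N$ of slope $e$. Fixing a suitable function on $X_{n-m/2}$, we get a non-zero $GL_m$-map $\Sc(GL_m/Sp_m)\to N$. By the choice of $m$ and (S1), its twist by $\nu^{-e}$ is square integrable modulo the centre. By (S2), $r_m\pi$ has a constituent $u(\delta)\nu^e\otimes\sigma$. Then $e-1/2$ is a slope of $\pi$, against Lemma \ref{L}.

So all these slopes are $\geq0$, and one of them is $0$ by (S1). Take $\mathbf m$ of maximal length such that $r^T_{\mathbf m}$ has a unitary central exponent, and take $N$ for this exponent. By maximality and (S1), $\Sc(X_{\mathbf m})\to N$ is square integrable modulo the centre. So $N$ is semisimple, and $r_{\mathbf m}\pi$ has a submodule $\bigotimes u(\delta_i)\otimes\pi'$. By second adjointness, $\pi$ is a quotient of the representation induced from it along the opposite parabolic subgroup. That representation is unitary, which proves the lemma.

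\subsection{The orbits that reach the slope $-1/2$}\label{orbits}
Fix $d$, and put $U=U_d$, $P=P_d$, $V'=U^\perp/U$. Let $M$ be the Levi quotient of $P$. To $J\in X$ attach
$$
U^1=U\cap JU\ \subset\ U^2=U\cap(JU)^\perp\ \subset\ U,
$$
and the image $W$ of $JU^2$ in $V'$, which is isotropic. Let $Q\subset M$ be the stabilizer of $U^1$, $U^2$ and $W$.

We recall the geometric lemma for symmetric spaces (\cite{O}, \S\S3--4). The group $P$ has finitely many orbits on $X$. The image in $M$ of the stabilizer of $J$ contains the unipotent radical of $Q$, so $r_d\Sc(PJ)$ is parabolically induced from $Q$. If it has an irreducible quotient $\sigma$, then $r_Q\tilde\sigma$ has a non-zero linear form that transforms by a modulus character under the Levi part of this stabilizer.

That Levi part contains the symplectic group of $U/U^2$, on which the character is trivial. It also contains the centre of $GL(U^1)$, on which the character is $\delta_{P^1\cap H}\delta_{P^1}^{-1/2}$; here $P^1$ and $H$ are the stabilizers of $U^1$ and $J$. Let $i,j$ be the multiplicities of the two eigenvalues of $J$ on $U^1$, and put $m=i+j$. The value of the character at a scalar $t$ is $|t|^\lambda$, where
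$$
\lambda=i(2n-i+1)+j(2n-j+1)-m(4n-m+1)/2
$$
in case (a), and $\lambda=i(N-i)+j(N-j)-m(2N-m-1)/2$ for $O_{2N}$. In both cases
$$
\lambda=\frac m2-\frac{(i-j)^2}2.\eqno(1)
$$

Let $Z$ be the closed set where $JU=U$ and $i=j$. It is empty if $d$ is odd. For $d$ even, the orbits of the unipotent radical on $Z$ are classified by the endomorphisms induced on $U$ and $V'$. The same computation gives
$$
r_d\Sc(Z)\simeq\Sc\bigl(GL_d(F)/GL_{d/2}(E)\bigr)\nu^{-1/2}\otimes\Sc(X_{n-d/2}).\eqno(2)
$$
Call $\delta$ \emph{$E$-distinguished} if $d$ is even and $\delta$ is a quotient of $\Sc(GL_d(F)/GL_{d/2}(E))$.

\begin{prop}\label{K}
Let $\pi=L(\varpi,\pi_0)$, let $T:\Sc(X)\to\pi$ be non-zero and square integrable, and let $\delta$ be an irreducible summand of $\varpi$, of dimension $d$. The surjection $\Sc(X)\to N_\delta(\pi)$ factors through restriction to $Z$. Consequently $\delta$ occurs once in $\varpi$ and is $E$-distinguished, and $L(\varpi-\delta,\pi_0)$ is distinguished.
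\end{prop}
Write $N=N_\delta(\pi)$. Suppose that $r_d\Sc(PJ)$ has a quotient $\delta\nu^{-1/2}\otimes\sigma$. The Jacquet modules of $\tilde\delta\nu^{1/2}$ are tensor products of generic irreducible representations, and these have no symplectic period \cite{HR}. So $U^2=U$. If $0<m<d$, the factor on $GL(U^1)$ has slope $>1/2$, which (1) forbids. If $m=d$, then (1) gives $i=j$.

Let $Y$ be the closed set where $\beta_J$ vanishes on $U$, and $O$ its open subset where $U\cap JU=0$. We have shown that only the orbits in $O$ and in $Z$ can contribute. Filtering by orbits, we see that the map factors through $\Sc(Y)$. It remains to prove that it vanishes on $\Sc(O)$.

Suppose that it does not. Choose an isotropic space $U_{2d}\supset U$, and let $Q'$ be the stabilizer of $U_{2d}/U$ in the group of $V'$. A point of $Y$ lies in $X^{(2d)}$ exactly when it lies in $O$ and $W$ pairs perfectly with $U_{2d}/U$. So $\Sc(Y\cap X^{(2d)})$ gives the functions supported on the open $Q'$-cell in the induced representation $r_d\Sc(O)$. The inclusion of this cell is the unit of the second adjunction. Therefore the map
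$$
\Sc(Y\cap X^{(2d)})\longrightarrow r_{Q'}N\eqno(3)
$$
is non-zero.

The set $Y\cap X^{(2d)}$ corresponds, in $GL_{2d}/Sp_{2d}$, to the alternating forms for which $U$ is Lagrangian. Consider the element $(t,t^{-1})$ of $GL(U)\times GL(U_{2d}/U)$. It preserves the pairing between $U$ and $U_{2d}/U$. The forms with a given pairing make up one orbit of the unipotent radical, of dimension $d(d-1)/2$, whose measure it multiplies by $|t|^{d(d-1)}$. It therefore acts on the normalized Jacquet module by $|t|^{d(d-1)-d^2}=|t|^{-d}$.

On the image of (3) the first $GL_d$ has slope $-1/2$. So the second has slope $1/2$, and the centre of $GL_{2d}$ has unitary exponents. But this image is a quotient of a Jacquet module of $r^T_{2d}$, whose slopes are positive by (S1). This contradiction proves the first assertion.

By (2), the centre of $GL_d$ now acts by scalars on $N$. The other assertions follow from Lemma \ref{L}(ii) and (2).

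\section{The support of $L^2(X)$}

\subsection{Limits}
\begin{lem}\label{closed}
The union of the $\Pi_\phi$, $\phi\in\Phi_n$, is closed in the unitary dual of $G$. So is the set of constituents of their restrictions, in the dual of the identity component.
\end{lem}
Let $\pi_j\in\Pi_{\phi_j}$ tend to $\pi$. For large $j$ the $\pi_j$ lie in one Bernstein component. By (M1), the summands of the $\phi_j$ then lie in finitely many classes modulo unramified twists. After passing to a subsequence, $\pi_j$ is a summand of $I(s_j)$, where
$$
I(s)=u(\delta_1\nu^{s^1})\times\cdots\times u(\delta_r\nu^{s^r})\rtimes\pi',
$$
the $\delta_i$ and $\pi'\in\Pi_{\phi'}$ are fixed, and the $s_j$ are imaginary and tend to some $s$. For $f\in\Sc(G)$ we get $\|\pi(f)\|\leq\lim\|I(s_j)(f)\|=\|I(s)(f)\|$. So $\pi$ is a summand of $I(s)$, and lies in a packet by \ref{known}. The same argument applies to the identity component.

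\subsection{Globalization}\label{global}
All four cases are allowed here.
\begin{thm}\label{W}
Every irreducible representation weakly contained in $L^2(X)$ belongs to $\Pi_\phi$ for some $\phi\in\Phi_n$.
\end{thm}
We may assume $n\geq1$ and replace $G$ by its identity component. We first construct a pair $\mathbf H\subset\mathbf G$ over a totally real field $K$. It will localize to $H\subset G$ at a place $v_0$, and $\mathbf G$ will be compact at infinity and quasi-split at all finite places.

In the symplectic cases, take $K$ of even degree with $K_{v_0}=F$. Let $D$ be the totally definite quaternion algebra that is split at all finite places. In case (d), use the orthogonal sum of two positive definite hermitian spaces over $D$. In case (a), use a positive definite hermitian space over $D\otimes K'$ and its trace form, where $K'/K$ is totally real and quadratic with $K'_{v_0}=E$. In the orthogonal cases, take a CM extension $K'/K$ with $K'_{v_0}=E$, a positive definite hermitian space with the required localization, and its trace form. The group $\mathbf G$ may fail to be quasi-split at finitely many finite places. We then replace $K$ by a totally real quadratic extension that is split at $v_0$ and non-split at those places.

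Choose another finite place $v_1$ at which the pair is split. By (S3), the $L^2$ space at $v_1$ weakly contains the unramified summand $\pi^1$ of $u(1)\times\cdots\times u(1)\rtimes1$, with $n$ factors $u(1)$. The real parts of its Satake exponents are $\pm1/2$, each $2n$ times, together with those of $\psi_0$.

Let $x$ be the base point. For $f\in\Sc(\mathbf G(\Af)/\mathbf H(\Af))$ put
$$
\Theta f(g)=\sum_{\gamma\in\mathbf G(K)/\mathbf H(K)}f(g^{-1}\gamma x).
$$
This is a function on the compact space $\mathbf G(K)\backslash\mathbf G(\Af)$. Take $f_i=h_i\otimes1_{Cx}$ for $i=1,2$. Here $h_i$ is a fixed function at the two places $v_0,v_1$, and $C$ is a compact open subgroup away from them. Then
$$
\langle\Theta f_1,\Theta f_2\rangle=\int_{\mathbf H(K)\backslash\mathbf G(\Af)}f_1(g^{-1}x)\sum_\gamma\overline{f_2(g^{-1}\gamma x)}\,dg.
$$
Since $\mathbf H(K)\backslash\mathbf H(\Af)$ is compact, we can keep $g$ in a compact set, and only finitely many $\gamma x$ occur. When $C$ is small enough, only $x$ remains. The integral is then $c_C\langle h_1,h_2\rangle$, with $c_C>0$ independent of the $h_i$. Hence, for $\pi$ as in the statement, there are automorphic representations $\Sigma_j$ in the image of $\Theta$, trivial at infinity, such that $\Sigma_{j,v_0}\to\pi$ and $\Sigma_{j,v_1}\to\pi^1$.

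By \cite{T}, $\Sigma_j$ has a global parameter $\boxplus_i\tau_i[b_i]$, with the $\tau_i$ self-dual and cuspidal, and its local components lie in the corresponding packets. We may assume that the $b_i$ and the degrees of the $\tau_i$ do not depend on $j$. For large $j$, $\Sigma_{j,v_1}$ is unramified, and its Satake parameter tends to that of $\pi^1$.

The $\tau_{i,v_1}$ are unramified by (M4). (A possible non-tempered part enters by induction from a linear group, and the inducing data must be unramified.) By \cite{LRS}, the real parts $y$ of their exponents stay in a compact subset of $]-1/2,1/2[$. By (M1), the real parts for $\Sigma_{j,v_1}$ are the $y+l$ with $l\in[(b_i-1)/2,-(b_i-1)/2]$. Their limits are in $\frac12\mathbb Z$, so every $y$ tends to $0$. The limiting multiset then determines the $b_i$. The parameter is therefore $\tau[2]\boxplus\Psi_0$, where $\tau$ has degree $2n$ and $\Psi_0$ has the same restriction as $\psi_0$ to the second $SL(2,\mathbb C)$.

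The cuspidal summands of $\tau$ are of symplectic type. They are regular algebraic, because $\Sigma_j$ is trivial at infinity. So they are tempered at every finite place (\cite{Ca}; \cite{BLGGT}, Theorem 2.1.1). Thus $\tau_{v_0}\in\Phi_n$.

It remains to identify $\Psi_0$. In case (b) it is zero. In cases (a) and (d) it involves a single character, which is trivial because the determinant is trivial. In case (c) it is orthogonal of degree two with determinant $\eta_{K'}$, hence induced from a Hecke character $\chi$ of $K'$. At almost every place $v$ that splits in $K'$, $\Sigma_{j,v}$ is an unramified quotient of $\Sc(SO_{4n+2}/GL_{2n+1})$. By \cite{S}, Theorem 1.2.1, its Satake parameter has the form $\{z_i^{\pm1}q_v^{\pm1/2}\}_{i\leq n}\cup\{1,1\}$. The eigenvalue $1$ cannot come from $\tau[2]$. So $\chi$ is trivial at a set of primes of $K'$ of density one, and $\Psi_0=1\boxplus\eta_{K'}$.

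Thus $\Sigma_{j,v_0}$ lies in one of our packets, and Lemma \ref{closed} completes the proof.

\subsection{A consequence for distinguished representations}
\begin{cor}\label{C}
In cases (a), (b), (c), every distinguished $\pi\in\mathcal C$ lies in some $\Pi_\phi$. If $\phi$ is elliptic, every $G$-map $\Sc(X)\to\pi$ is square integrable.
\end{cor}
If $T\neq0$ is square integrable, apply the theorem to $\pi$. If it is not, apply the theorem to the representation $\pi'$ of Lemma \ref{R}; then $\pi$ lies in a packet with non-elliptic parameter. The last assertion follows because the packets are disjoint.

\section{The discrete series of $X$}

\subsection{Their parameters are elliptic}\label{elliptic}
\begin{thm}\label{E}
In cases (a), (b), (c), every discrete series of $X$ lies in $\Pi_\phi$ with $\phi$ elliptic.
\end{thm}
By Theorem \ref{W}, the discrete series is some $\pi=L(\varpi,\pi_0)\in\Pi_\phi$. Let $\delta$ be an irreducible summand of $\varpi$. By Proposition \ref{K}, it occurs once and $L(\varpi-\delta,\pi_0)$ is distinguished. Corollary \ref{C} and Remark \ref{support} then give:
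$$
\delta\text{ is symplectic, and }L(\varpi-\delta,\pi_0)\in\Pi_{\phi-\delta}.\eqno(1)
$$
Suppose that $\phi$ is not elliptic. Choose $\delta=\rho\otimes S_a$ with $\delta\oplus\tilde\delta\subset\phi$ and $a$ maximal. Then $\pi$ embeds in some $u(\delta)\rtimes\pi'$. So $N_\delta(\pi)\neq0$, and $\delta$ occurs in $\varpi$. By (1), $\delta$ is symplectic. By maximality, $\rho\otimes S_{a+2}$ occurs at most once in $\phi$. Now (1) contradicts Proposition \ref{P}, and the theorem is proved.

\subsection{Their Langlands data}\label{explicit}
\begin{thm}
We keep cases (a), (b), (c).

(i) Let $L(\varpi,\pi_0)\in\Pi_\phi$ be a discrete series of $X$. Then $\varpi$ is the sum of the $E$-distinguished summands of $\phi$, and $\pi_0$ is a distinguished member of $\Pi_{\phi-\varpi}$.

(ii) Suppose that $E$ is split. The discrete series of $X$ are exactly the $L(\phi,\pi_0)$ with $\phi\in\Phi_n$ elliptic. Here $\pi_0$ is trivial in cases (a) and (b), and is the trivial character or the determinant of $O_2$ in case (c). Each occurs once in $L^2(X)$.
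\end{thm}
The representation in \ref{elliptic}(1) is distinguished and has an elliptic parameter. By Corollary \ref{C} it is again a discrete series. Repeating this, we see that the summands of $\varpi$ are $E$-distinguished and that $\pi_0$ is a distinguished member of $\Pi_{\phi_0}$, where $\phi_0=\phi-\varpi$.

Conversely, let $\delta$ be $E$-distinguished and let $\pi_1\in\Pi_{\phi_1}$ be distinguished. By \ref{orbits}(2) and Frobenius reciprocity, $\delta\nu^{-1/2}\rtimes\pi_1$ has a distinguished constituent $\pi^+$. It lies in $\mathcal C$, so Corollary \ref{C} and Remark \ref{support} give
$$
\pi^+\in\Pi_{\phi_1\oplus\delta}.\eqno(1)
$$
Suppose that $\phi_0$ has an $E$-distinguished summand $\delta$, and take $\pi_1=\pi_0$. Proposition \ref{P} applies to $\phi_0\oplus\delta$. Its first assertion gives $N_\delta(\pi^+)\neq0$, so $\pi^+=L(\delta,\pi_0)$. Its second assertion gives $\pi_0\notin\Pi_{\phi_0}$, which is false. This proves (i).

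Let $E$ be split. Every symplectic $\delta$ is then $E$-distinguished \cite{Ma}, with multiplicity one \cite{JR}. By (i), a discrete series has $\varpi=\phi$. The space $X_0$ has one point in cases (a) and (b), and two in case (c). This gives the stated $\pi_0$, each with multiplicity one.

We prove existence and multiplicity one by induction on $n$. Write $\phi=\phi_1\oplus\delta$ and take $\pi_1=L(\phi_1,\pi_0)$. By (1) and Corollary \ref{C}, $\pi^+$ is a discrete series. It therefore has $\varpi=\phi$. Being a constituent of $\phi\nu^{-1/2}\rtimes\pi_0$, it equals $L(\phi,\pi_0)$. Finally, Proposition \ref{K} embeds the space of square integrable maps to $\pi^+$ in
$$
\Hom\bigl(\Sc(GL_d(F)/GL_{d/2}(E)),\delta\bigr)\otimes\Hom\bigl(\Sc(X_{n-d/2}),\pi_1\bigr).
$$
By Corollary \ref{C} and the induction hypothesis, this has dimension one. So (ii) holds.

\begin{rem}
By Corollary \ref{C} and (i), a distinguished tempered representation lies in an elliptic packet $\Pi_\phi$, and no summand of $\phi$ is $E$-distinguished. So there is none if $E$ is split and $n\geq1$. When $E$ is a field, we do not determine which tempered members of these packets occur, nor their multiplicities.
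\end{rem}
Ellipticity holds here because a submodule of $u(\delta)\rtimes\pi'$ has the slope $-1/2$.

\subsection{The case of unequal ranks}
\begin{thm}\label{D}
In case (d), every discrete series of $X$ lies in $\Pi_\phi$ with $\phi$ elliptic.
\end{thm}
We allow any $k\geq0$; the value $k=0$ is case (a) with $E$ split. We compare $L^2(X)$ with a representation that does not depend on $k$, by integrating matrix coefficients as in \cite{Li}.

Let $G'$ be the split group $O_{4n}$, with Siegel parabolic subgroup $GL_{2n}N'$. The Weil representation $\omega$ of $G\times G'$ acts on $\Sc(V^{2n})$. The symplectic frames form a closed subset of $V^{2n}$, whose quotient by $Sp_{2n}$ is $X$. Restriction followed by integration over $Sp_{2n}$ is a surjection $p:\omega\to\Sc(X)$. The Shalika subgroup $S=Sp_{2n}N'$ acts on $p$ through a unitary character $\chi$. Let $R$ be the unitary representation of $G'$ induced from $\chi^{-1}$. It does not depend on $k$, and $R\simeq R\otimes\det$.

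Let $f(h)=\langle\omega(h)\xi_1,\xi_2\rangle$. We check that $R(f)$ converges. Index the Cartan double cosets of $G'$ by $|t_1|\leq\cdots\leq|t_{2n}|\leq1$. On such a coset, $f=O(\prod|t_i|^{2n+k})$. The representation $L^2(S\backslash G')$ is induced from $L^2(Sp_{2n}\backslash GL_{2n})$. By (S2), its unramified spectrum has exponents $\pm1/2$. By the usual estimate of spherical functions, the characteristic function of the coset acts on it with norm
$$
O\Bigl(\prod_i|t_i|^{-(2n-i)-1/2-\epsilon}\Bigr).
$$
The resulting series converges. So $|f|$ acts boundedly on $L^2(S\backslash G')$. It follows that $R(f)$ is bounded and that $f$ is integrable over $S$.

Fourier inversion on $N'$ gives $\int_Sf\chi^{-1}=\langle p\xi_1,p\xi_2\rangle$, for suitable measures. For $\varphi\in R$ smooth and compactly supported modulo $S$, put
$$
\Lambda(\xi,\varphi)=\int_{S\backslash G'}\varphi(h)\,p(\omega(h)\xi)\,dh.
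$$
These functions span $\Sc(X)$. The map $\Lambda$ is $G$-equivariant and $G'$-invariant, and unfolding gives
$$
\langle\Lambda(\xi_1,\varphi_1),\Lambda(\xi_2,\varphi_2)\rangle=\langle R(f)\varphi_1,\varphi_2\rangle.\eqno(1)
$$

If $\pi\otimes\sigma$ is an irreducible quotient of $\omega$, the extended support of $\pi$ is obtained from that of $\sigma$ by adding $\nu^k,\dots,\nu^{-k}$ (\cite{Ku}, with \cite{AG} for the cuspidal case). Call this operation $\iota$. Extended supports are points of the Bernstein variety of a linear group. A regular function $z$ on that variety defines an element of the Bernstein centre of $G$, and $z\circ\iota$ defines one for $G'$. They act in the same way on $\omega$, as one sees from its unitary spectral decomposition. Irreducible representations of $G'$ are self-dual, so
$$
z\Lambda(\xi,\varphi)=\Lambda(\xi,(z\circ\iota)\varphi).
$$
On the extended supports of unitary representations, these functions separate points and are stable under complex conjugation. Let $e_X$ and $e_R$ be the associated spectral projections. By (1) and the Stone--Weierstrass theorem, for every Borel set $B$,
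$$
\langle e_X(B)\Lambda(\xi_1,\varphi_1),\Lambda(\xi_2,\varphi_2)\rangle=\langle R(f)e_R(\iota^{-1}B)\varphi_1,\varphi_2\rangle.\eqno(2)
$$

Only finitely many irreducible representations have a given extended support. So the atoms of $e_X$ and $e_R$ correspond to irreducible subrepresentations. Let $\pi\in\Pi_\phi$ be a discrete series of $X$. By (2) and (M1), $R$ has an irreducible subrepresentation $\sigma$ whose extended support is that of $\phi\otimes S_2$. The same is true of $\sigma\otimes\det$.

Now take $k=0$. The coefficients $f$ are the restrictions of the Siegel--Weil sections in the degenerate principal series of $O_{8n}$ at $s=1/2$. These sections and their twists by the determinant span that series (\cite{GI}, Proposition 7.2). In particular the $f$ and the $f\det$ span a space containing $\Sc(G')$. So some $f$ acts non-trivially on $\sigma$ or on $\sigma\otimes\det$. By (2), the space $Sp_{4n}/Sp_{2n}\times Sp_{2n}$ has a discrete series whose extended support is that of $\phi\otimes S_2\oplus1$. Theorem \ref{E} and (M1) show that $\phi$ is elliptic, as required.

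\section{The Plancherel decomposition}\label{final}
\begin{thm}
In each of the cases (a)--(d), $L^2(X)\simeq\int^\oplus_{\Phi_n}\mathcal H_\phi\,d\phi$, where $\mathcal H_\phi$ is a direct sum, possibly empty, of members of $\Pi_\phi$.
\end{thm}
By (S2) and (S3), $L^2(X)$ embeds in a countable sum of representations
$$
\int^\oplus u(\delta_1\nu^{s_1})\times\cdots\times u(\delta_r\nu^{s_r})\rtimes\pi'\ ds.
$$
Here $ds$ is the Haar measure on the torus of unitary unramified twists, and $\pi'$ is a discrete series of some $X_{n'}$. By Theorems \ref{E} and \ref{D}, $\pi'\in\Pi_{\phi'}$ with $\phi'$ elliptic. By \ref{known}, the integrand is a sum of members of $\Pi_\phi$, where
$$
\phi=\phi'\oplus\bigoplus_i(\delta_i\nu^{s_i}\oplus\tilde\delta_i\nu^{-s_i}).
$$
Because $\phi'$ is elliptic, the image of $ds$ is one of the measures that make up $d\phi$. The countable sum therefore has a decomposition of the required form. The packets are finite and pairwise disjoint, so every subrepresentation decomposes over $\Phi_n$ in the same way. This proves the theorem.

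\end{document}
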